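# A Palais–Smale theorem for minimal surfaces, and min-max minimal surfaces in every closed Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet energy, as a function of both the map and the conformal structure, satisfies the Palais–Smale condition up to bubbling, with no loss of energy. We use this to strengthen Zhou's min-max theorem for tori. The new theorem allows any genus, any number $k$ of parameters, and slices of changing topology. For every ambient metric, all almost maximal slices are close to minimal surfaces of total Morse index at most $k$. As a consequence, every closed Riemannian manifold of dimension $d\ge3$ contains a closed branched minimal surface of index at most $d-2$.

## 1. Introduction

Let $(N,h)$ be a closed connected Riemannian manifold, isometrically embedded in $\mathbb R^q$. We write $E$ for Dirichlet energy and $A$ for mapping area.

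A *minimal surface* is a smooth weakly conformal harmonic map $v:S\to N$ from a closed, possibly disconnected Riemann surface. On each component it is constant or a branched minimal immersion. Its index $\operatorname{ind}v$ is the largest dimension of a space of normal fields, compactly supported in $\{dv\ne0\}$, on which the second variation of **area** is negative definite. Thus indices add over the components of $S$, even when their images coincide.

### 1.1. Previous results

Extending the work of Colding–Minicozzi on spheres [CM], Zhou [Z1, Theorem 1.1] treated one-parameter sweepouts by tori of width $W>0$. He constructed a minimizing sequence in which every slice of energy close to $W$ is varifold-close to a union of minimal spheres and at most one minimal torus. The strongest later results I know are these.

* Zhou [Z2] proved the same statement in genus at least two.
* Sun [S] showed that, for generic $h$, the torus width is attained by some configuration of total energy index at most one.
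* Pigati–Rivière [PR], using work of Rivière and Michelat, showed that the width of a $k$-dimensional admissible family of immersions of a fixed surface is attained by some minimal surface of index at most $k$.
* Cheng–Zhou [CZ] developed harmonic replacement for multiparameter sweepouts by a fixed surface. Using multisections, they proved that every closed Riemannian manifold of dimension $4$ or $5$ contains a nonconstant minimal surface. Their result applies to oriented $N$ whenever $H_4(N;\mathbb Z)$ or $H_5(N;\mathbb Z)$ is nonzero.

Existence was also known in dimension three [Pi], when $N$ is not aspherical [SU1], and when $N$ contains an incompressible surface [SY, SU2].

### 1.2. The setting

We consider two kinds of $k$-parameter families of surfaces $\Sigma_x$, $x\in X$.

**Type I (fixed topology).** Here $X$ is a compact Euclidean polyhedron of dimension at most $k$, and $\Sigma_x=\Sigma$ is a closed oriented surface. A *sweepout* is a continuous map $x\mapsto u_x\in C^0\cap W^{1,2}(\Sigma,N)$, and a homotopy is a continuous path of such maps. A *fibre metric* is a $C^\infty$-continuous family of smooth metrics $g_x$.

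**Type II (changing topology).** Let $k\ge1$ and let $P$ be a closed oriented $(k+2)$-pseudomanifold. This means a finite simplicial complex which is a union of coherently oriented $(k+2)$-simplices, each $(k+1)$-simplex lying in exactly two of them. Let $f:P\to\mathbb R^k$ be affine on simplices, with the images of any $k+1$ vertices affinely independent. Let $X$ be a closed cube containing $f(P)$ in its interior.

Let $P^\circ$ be the complement of the $k$-skeleton, and put $\Sigma_x=f^{-1}(x)\cap P^\circ$. In §4 we give $P^\circ$ a smooth structure for which $f$ is a submersion. A *sweepout* is a Lipschitz map $u:P\to N$ that is smooth on $P^\circ$. Its slices are $u_x=u|_{\Sigma_x}$, and homotopies are ordinary homotopies. A *fibre metric* is a smooth metric on $\ker df$ over $P^\circ$, uniformly equivalent to the piecewise flat one.

In either case, let $Y\subset X$ be closed. Let $\mathcal A$ be a nonempty set of sweepouts, closed under homotopies that are constant over $Y$. Put
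$$W=\inf_{u\in\mathcal A}\max_{x\in X}A(u_x),\qquad a=\sup_{u\in\mathcal A,\ y\in Y}A(u_y),$$
with $a=0$ if $Y$ is empty.

**Definition.** Maps $u_n:(M_n,g_n)\to N$ on closed oriented surfaces *bubble converge* to a minimal surface $v:S\to N$ if the following holds. There are a finite set $Z\subset S$ and smooth embeddings $\phi_n$ into $M_n$, defined on any given compact subset of $S\setminus Z$ for large $n$, such that:

* **(B1)** The conformal classes $\phi_n^*[g_n]$ converge locally uniformly to that of $S$.
* **(B2)** Let $S_r$ be $S$ minus open coordinate discs of radius $r$ about $Z$. For each small $r$ and all large $n$, $M_n\setminus\phi_n(S_r)$ is a disjoint union of discs and annuli.
* **(B3)** $u_n\circ\phi_n\to v$ strongly in $W^{1,2}_{\rm loc}(S\setminus Z)$.
* **(B4)** $E(u_n,g_n)\to E(v)=A(v)$.

If the domains have punctures, we fill them in first. The total genus of $S$ is at most that of $M_n$ for large $n$.

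Bubble convergence implies varifold convergence. Indeed, the integrands $\psi(u,\operatorname{im}du)\,|\partial_1u\wedge\partial_2u|$ are continuous in $(u,du)$ with quadratic growth. So their integrals converge on compact sets by (B3), and (B4) controls the remainder.

### 1.3. New results

**Theorem A.** *Consider a $k$-parameter family of either type with $W>a$. Let $u^n\in\mathcal A$ be any sequence with $\max_xA(u^n_x)\to W$. Let $\mathcal C$ be the set of minimal surfaces $v$ with*
$$A(v)=W,\qquad \operatorname{ind}v\le k,$$
*and total genus at most the largest total genus of a slice.*

1. *There are $x_n\in X$ such that a subsequence of the unmodified slices $u^n_{x_n}$, with suitable domain metrics, bubble converges to an element of $\mathcal C$.*
2. *There are $\rho^n\in\mathcal A$, homotopic to $u^n$ relative to $Y$, and fibre metrics $g^n$ with $\max_xE(\rho^n_x,g^n_x)\to W$, with the following property. Every sequence of slices with $n\to\infty$ and energy tending to $W$ has a subsequence that bubble converges to an element of $\mathcal C$.*

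*In particular, for every $\varepsilon>0$ there are $\delta>0$ and $n_0$ such that*
$$n>n_0,\quad E(\rho^n_x,g^n_x)>W-\delta\quad\Longrightarrow\quad d_V(\rho^n_x,\mathcal C)<\varepsilon,$$
*where $d_V$ is the varifold distance.*

Zhou's theorem is the last assertion for $\Sigma=T^2$, $X=[0,1]$ and $Y=\{0,1\}$, without the index bound. To recover his notation $(\rho_n,\tau_n)$, uniformize the metrics $g^n_t$. The normalized uniformizing maps depend continuously on $t$ in $C^\infty$ [EE].

Even for tori, Theorem A goes beyond [S] and [PR], since the index bound holds for limits of all almost maximal slices, for every $h$. Allowing the topology to change gives the following.

**Theorem B.** *If $H_d(N;\mathbb Z)\neq0$ for some $d\ge3$, then $N$ contains a nonconstant minimal surface of index at most $d-2$. Every closed Riemannian manifold of dimension $d\geq 3$, orientable or not, contains such a surface.*

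To my knowledge, the general existence statement is new in every dimension $d\ge6$. The surface may be branched or multiply covered.

Zhou [Z1, end of §5] asked when his construction yields an actual torus. Corollary C in §6 gives a sufficient condition and a class of examples.

The main new tool is the compactness theorem in §3. It uses no harmonic replacement and no regularization of the functional.

## 2. Almost critical pairs

Fix $k$. Let $\Pi:\mathbb R^q\to\mathbb R^q$ be smooth, compactly supported, and equal to the nearest point projection near $N$.

A *pair* $(u,g)$ on an oriented surface $M$ consists of a smooth metric $g$ and a finite energy map $u\in W^{1,2}_{\rm loc}(M,N)$. We require $(M,g)$ to be conformally a closed Riemann surface $\overline M$ minus finitely many points. Then $u\in W^{1,2}(\overline M,N)$. In this section $E(u,g)\le\Lambda$, and constants depend only on $\Lambda$ and $N$.

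A *variation* is $\xi=(V,b)$, with $V\in C_c^\infty(M,\mathbb R^q)$ and $b\in C_c^\infty(M,\operatorname{Sym}^2T^*M)$. Set
$$\|\xi\|=\|V\|_\infty+\|dV\|_2+\big\||b|_g\big\|_\infty,\qquad \mathcal E(\xi)=E\big(\Pi(u+V),\,g+b\big).$$
Both are unchanged when $g$ and $b$ are multiplied by the same positive function. Let $E'(\xi)$ and $E''(\xi)$ be the first and second derivatives of $\mathcal E(t\xi)$ at $t=0$.

**Definition.** The pair is *$\varepsilon$-good* if

* $|E'(\xi)|\le\varepsilon\|\xi\|$ for all variations, and
* there is no $(k+1)$-dimensional space of variations on which $E''(\xi)<-\varepsilon\|\xi\|^2$ for all $\xi\neq0$.

Palais–Smale sequences with second order information of this kind appear in [FG].

In a $g$-orthonormal frame,
$$\mathcal E(\xi)=\int Q(u+V,b)[du+dV]\,d{\rm vol}_g.$$
Here $Q(y,b)$ is a nonnegative quadratic form whose coefficients have bounded derivatives of all orders for $y\in\mathbb R^q$ and $|b|\le\frac12$. Cauchy–Schwarz therefore gives
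$$\|D^m\mathcal E(\xi)\|\le C_0\qquad (m\le3,\ \|\xi\|\le\tfrac12).\tag{1}$$
This also holds for nonsmooth $\xi$ without compact support.

**Lemma 2.1.** *For each $\varepsilon>0$ there is $\kappa(\varepsilon)>0$ with the following property. If $(u,g)$ is $\varepsilon$-good and $(u',g')$ is a pair with $\|(u'-u,g'-g)\|\le\kappa(\varepsilon)$, then $(u',g')$ is $2\varepsilon$-good.*

*Proof.* The first and second variations at $(u',g')$ are the derivatives of $\mathcal E$ at $(u'-u,g'-g)$. The two norms differ by a factor $1+O(\kappa)$. Apply (1). ∎

**Lemma 2.2.** *For each $\varepsilon>0$ there is $\eta>0$ with the following property. Suppose $(u,g)$ is not $2\varepsilon$-good, and $\chi:M\to[0,1]$ is smooth with*
$$\|d\chi\|_2<\eta,\qquad \int(1-\chi)|du|^2<\eta^2.\tag{2}$$
*Then variations supported in $\operatorname{supp}\chi$ already show that $(u,g)$ is not $\frac32\varepsilon$-good.*

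*Proof.* The integrand of $E'$ is linear in $J=(V,dV,b)$, and is bounded by
$$C|du||dV|+C|du|^2(|V|+|b|).$$
The integrand of $E''$ is $|d\Pi(u)dV|^2$ plus a quadratic form in $J$ bounded by
$$C|du||dV|(|V|+|b|)+C|du|^2(|V|+|b|)^2.$$

Passing from $\xi$ to $\chi\xi$ replaces $J$ by $\chi J+(0,V\,d\chi,0)$, and $\|V\,d\chi\|_2\le\eta\|\xi\|$. Replacing $J$ by $\chi J$ does not increase the term $|d\Pi(u)dV|^2$. Its effect on the other terms is controlled by (2) and Cauchy–Schwarz. Hence
$$\|\chi\xi\|\le(1+\eta)\|\xi\|,\qquad |E'(\chi\xi)-E'(\xi)|\le C\eta\|\xi\|,\qquad E''(\chi\xi)\le E''(\xi)+C\eta\|\xi\|^2.$$
For small $\eta$ this proves the lemma. Multiplication by $\chi$ is injective on the relevant negative space, because $E''(\chi\xi)<0$ for each nonzero $\xi$ in it. ∎

Logarithmic cutoffs around finitely many points satisfy (2). So **a pair that is $\varepsilon$-good on $M$ is $2\varepsilon$-good on $\overline M$.**

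## 3. The Palais–Smale theorem

**Theorem 3.1.** *Let $(u_n,g_n)$ be $\varepsilon_n$-good pairs of bounded energy, with $\varepsilon_n\to0$. Suppose the surfaces $\overline M_n$ have bounded genus and a bounded number of components. Then a subsequence bubble converges to a minimal surface of index at most $k$. Only the first condition in the definition of goodness is needed for the convergence.*

For Palais–Smale sequences in the map variable alone, the energy identity is false [Pa]. Varying the metric as well forces almost conformality, which was also used to control necks in [CM]. We exploit it through an inequality in the spirit of Wente's [We].

### 3.1. The key inequality

For a map $w$ on a planar domain, let
$$H(w)=|\partial_1w|^2-|\partial_2w|^2-2i\,\partial_1w\cdot\partial_2w.$$
We write $\|\mu\|$ for the total variation of a measure.

**Lemma 3.2.** *Let $w\in W^{1,2}_{\rm loc}(\mathbb R^2,\mathbb R^q)$ with $\nabla w\in L^2$. Suppose $\Delta w=\mu+\operatorname{div}F$, where $\mu$ is a finite measure and $F\in L^2$. Then*
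$$\|\nabla w\|_2^2\le C(q)\big(\|\mu\|^2+\|F\|_2^2+\|H(w)\|_1\big).\tag{3}$$

*Proof.* Let $\mathsf K(x)=x/(2\pi|x|^2)$, and let $G$ be the $L^2$ projection of $F$ onto curl-free fields. The field $\nabla w-G-\mathsf K*\mu$ has zero curl and divergence, so it is harmonic. It lies in $L^1+L^2+L^3$, so it vanishes by the mean value property. Thus
$$\nabla w=\mathsf K*\mu+G,\qquad\|G\|_2\le\|F\|_2.\tag{4}$$

Consider
$$I(y,z)=\int_{\mathbb R^2}|\mathsf K(x-y)\wedge \mathsf K(x-z)|\,dx.$$
It vanishes for $y=z$. For $y\ne z$ it is finite: the integrand is $O(|x-y|^{-1})$ near $y$, $O(|x-z|^{-1})$ near $z$, and $O(|x|^{-3})$ at infinity. It is invariant under translations, rotations and dilations, so it is then an absolute constant. By Tonelli's theorem, for any two components of $\mu$,
$$\int|(\mathsf K*\mu^i)\wedge(\mathsf K*\mu^j)|\le C\|\mu^i\|\,\|\mu^j\|.$$
Together with (4), this gives
$$A(w)\le\sum_{i<j}\int|\nabla w^i\wedge\nabla w^j|\le C\|\mu\|^2+C\|F\|_2\big(\|\nabla w\|_2+\|F\|_2\big).$$

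If $s_1\ge s_2$ are the singular values of $\nabla w$, then $|H(w)|=s_1^2-s_2^2\ge(s_1-s_2)^2$. Hence $\|\nabla w\|_2^2\le2A(w)+\|H(w)\|_1$. Young's inequality gives (3). ∎

### 3.2. Local compactness and necks

In conformal coordinates,
$$E'(V,0)=\int\nabla u\cdot\nabla V+\Gamma(u)(\nabla u,\nabla u)\cdot V,\qquad E'(0,b)=-\frac12\int\Big\langle u^*h-\tfrac12|du|^2g,\ b\Big\rangle.$$
Here $\Gamma$ is smooth and bounded, and $\Delta u=\Gamma(u)(\nabla u,\nabla u)$ is the harmonic map equation.

Apply Hahn–Banach to the first formula, using the embedding $V\mapsto(V,\nabla V)\in C_0\times L^2$. Take the supremum over $b$ in the second. On any conformally parametrized discs or cylinders, the sequence in Theorem 3.1 then satisfies
$$\Delta u_n=\Gamma(u_n)(\nabla u_n,\nabla u_n)+\sigma_n+\operatorname{div}F_n,\qquad \|\sigma_n\|+\|F_n\|_2+\|H(u_n)\|_1\to0.\tag{5}$$
This remains true for parametrizations whose conformal distortion tends uniformly to zero. Indeed, such distortion changes $E'$ by $o(1)$ in the dual norm, by (1).

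**Lemma 3.3.** *There is $\varepsilon_0=\varepsilon_0(N)>0$ with the following property. Let $u_n$ be maps from a disc to $N$ that have bounded energy and satisfy (5). Then a subsequence converges weakly to a smooth weakly conformal harmonic map $v$, and*
$$|\nabla u_n|^2dx\rightharpoonup|\nabla v|^2dx+\sum_i m_i\delta_{p_i},\qquad m_i\ge\varepsilon_0.$$
*The convergence is strong in $W^{1,2}_{\rm loc}$ away from the finitely many points $p_i$.*

*Proof.* Put $\mu_n=\Gamma(u_n)(\nabla u_n,\nabla u_n)+\sigma_n$. After passing to a subsequence, $u_n\to v$ weakly in $W^{1,2}$ and strongly in $L^2$. We may also assume $|\nabla u_n|^2dx\rightharpoonup e$ and $\mu_n\rightharpoonup\mu$ as measures. Then $\Delta v=\mu$ and $|\mu|\le Ce$.

Let $w_n=u_n-v$, and let $\varphi\ge0$ be smooth with compact support in the disc. Then $\Delta(\varphi w_n)=\nu_n+\operatorname{div}\tilde F_n$, where
$$\nu_n=\varphi(\mu_n-\mu)-\nabla\varphi\cdot F_n-w_n\Delta\varphi,\qquad\tilde F_n=\varphi F_n+2w_n\nabla\varphi.$$
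So $\|\tilde F_n\|_2\to0$ and $\limsup\|\nu_n\|\le C\int\varphi\,de$.

Since $\mathsf K\in L^1_{\rm loc}$, the sequence $\mathsf K*\nu_n$ is precompact in $L^1_{\rm loc}$ by the Kolmogorov–Riesz criterion. By (4) and weak convergence, $\nabla w_n\to0$ in $L^1_{\rm loc}$. As $\nabla w_n$ is bounded in $L^2$, it follows that $|\nabla v||\nabla w_n|\to0$ in $L^1_{\rm loc}$. This has two consequences.

* We have $|\nabla w_n|^2dx\rightharpoonup\lambda:=e-|\nabla v|^2dx$.
* We have $H(v)=0$, because $H(u_n)\to H(v)$ locally in measure. Hence $H(w_n)\to0$ in $L^1_{\rm loc}$, and $\|H(\varphi w_n)\|_1\to0$.

Applying (3) to $\varphi w_n$ now gives
$$\int\varphi^2\,d\lambda\le C_1\Big(\int\varphi\,de\Big)^2,\qquad C_1=C_1(N).$$
By regularity of measures, $\lambda(B)\le C_1e(B)^2$ for every Borel set $B$.

We finish as in Lions' concentration-compactness lemma [L]. For any $\theta>0$, partition the complement of the atoms of $e$ into sets of $e$-measure at most $\theta$. Summing the inequality and letting $\theta\to0$ shows that $\lambda$ vanishes on this complement. At an atom of mass $m$ we have $m\le C_1m^2$, so $m\ge\varepsilon_0:=1/C_1$.

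Away from the atoms the convergence is strong, so $v$ is weakly harmonic there. Weakly harmonic maps from surfaces are smooth [Hé]. Isolated singularities of finite energy are removable [SU1]. ∎

**Lemma 3.4.** *Let $u_n:(0,T_n)\times S^1\to N$ satisfy (5), with $T_n\to\infty$ and $\int|\nabla u_n|^2\ge c>0$. Then the supremum of the energies on the bands $(t,t+1)\times S^1$ does not tend to zero.*

*Proof.* Suppose it does. Fix a small $\theta\in(0,c)$, and shorten the cylinders so that $\int|\nabla u_n|^2=\theta$. Their lengths still tend to infinity.

Let $\chi(t)$ vanish near both ends and equal $1$ near $[1,T_n-1]$, with uniformly bounded derivatives. On each of the two end bands, replace $u_n$ by $m+\chi(u_n-m)$, where $m$ is its mean on that band. Extend by these two constants to obtain $w_n:\mathbb R\times S^1\to\mathbb R^q$.

The energies on the end bands tend to zero. By the Poincaré inequality and (5), $\Delta w_n=\nu_n+\operatorname{div}(\chi F_n)$ with
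$$\|\nu_n\|\le C\theta+o(1),\qquad\|H(w_n)\|_1\to0,\qquad\|\nabla w_n\|_2^2\to\theta.$$
Identify the cylinder conformally with $\mathbb C\setminus\{0\}$. All quantities in (3) are conformally invariant, and $w_n$ is constant near $0$. Thus (3) gives $\theta\le C\theta^2$, which is false for small $\theta$. ∎

### 3.3. Proof of Theorem 3.1

By Lemma 2.2 we may assume that the surfaces $M_n$ are closed. We may also assume they have a fixed topological type.

**Step 1: a maximal partial limit.** A *partial limit* is a subsequence together with data $(S,Z,\phi_n,v)$ satisfying (B1)–(B3).

Any data $(S,Z,\phi_n)$ satisfying (B1) and (B2) yield a partial limit. To see this, apply Lemma 3.3 on countably many discs covering $S\setminus Z$, and take a diagonal subsequence. Add the finitely many atoms to $Z$, which only adds discs in (B2). Finally, extend $v$ over $Z$ by removal of singularities.

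Such data exist. Mark three points on each component of $M_n$, and apply Deligne–Mumford compactness [Hu, Chapter IV]. It says that a subsequence of the punctured hyperbolic surfaces, cut along finitely many shrinking disjoint closed geodesics, converges smoothly on compact sets, up to diffeomorphisms, to a surface $S\setminus Z$. The complement of $\phi_n(S_r)$ consists of discs about the marked points and annuli about those geodesics.

By the monotonicity formula, each nonconstant component of a minimal surface has area at least a positive constant depending only on $N$. Also $E(v)\le\liminf E(u_n,g_n)$. We may therefore choose a partial limit with the **largest number of nonconstant components**.

**Step 2: the energy identity.** Suppose (B4) fails. Pass to a subsequence with $\lim E(u_n,g_n)>E(v)$.

Choose $r_n\to0$ so slowly that (B2) holds for $r=r_n$, and the following hold on $S_{r_n^2}$: the map $\phi_n$ is defined, its conformal distortion tends to zero, and $\|d(u_n\circ\phi_n)-dv\|_2\to0$. The set $M_n\setminus\phi_n(S_{r_n})$ has at most $|Z|$ components. So one of them, $R_n$, carries energy at least some $c>0$.

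Identify $R_n$ conformally with $(0,T_n)\times S^1$. If $R_n$ is a disc, first remove a point to get a half-infinite cylinder. Then truncate it at a $T_n>n$ so large that the energy beyond $T_n-n$ is less than $1/n$.

Each boundary circle of $R_n$ has an adjacent collar $\phi_n(\{r_n^2<|z|<r_n\})\subset R_n$. The modulus of this collar tends to infinity and its energy tends to zero. By Grötzsch's theorem [Ah], a ring domain of conformal length $\ell$, with outer boundary $\{|z|=1\}$ and surrounding $0$, contains $\{4e^{-\ell}<|z|<1\}$. Hence $T_n\to\infty$, and the energy within any fixed distance of either end tends to zero.

By Lemma 3.4, along a subsequence there are bands $(t_n,t_n+1)\times S^1$ with energy bounded below. Necessarily $t_n\to\infty$ and $T_n-t_n\to\infty$.

Restrict $\phi_n$ to $S_{r_n}$. Add to $S$ the sphere $(\mathbb R\times S^1)\cup\{\pm\infty\}$, with $\pm\infty\in Z$, embedded by translation by $t_n$. Conditions (B1) and (B2) persist, so we get a new partial limit. By maximality, its map is constant on the new sphere. Therefore the limiting energy measure has an atom at some $p\in\mathbb R\times S^1$.

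Take a small closed coordinate disc $D$ about $p$ containing no other atom. Choose $s_n>0$ and $z_n\in D$ such that the translated maps satisfy
$$\int_{B_{s_n}(z_n)}|\nabla u_n|^2=\max_{z\in D}\int_{B_{s_n}(z)}|\nabla u_n|^2=\frac{\varepsilon_0}2.$$
Then $s_n\to0$ and $z_n\to p$. On any fixed unit disc, the rescaled maps $u_n(z_n+s_n\,\cdot)$ eventually have Dirichlet integral at most $\varepsilon_0/2$. By Lemma 3.3 they subconverge strongly on compact subsets of $\mathbb C$, and the limit is nonconstant.

Remove a slowly shrinking disc about $p$ from the domain of the previous embedding. Add the sphere $\mathbb C\cup\{\infty\}$, with $\infty\in Z$, embedded by $z\mapsto z_n+s_nz$ inside that disc. In (B2), the disc about $p$ becomes an annulus. We have obtained a partial limit with one more nonconstant component. This contradiction proves (B4).

**Step 3: the index.** Suppose the second variation of area of $v$ is negative definite on a $(k+1)$-dimensional space of normal fields $V$, compactly supported in $\{dv\ne0\}$. Using logarithmic cutoffs, we may assume that they vanish near $Z$. Near their supports, represent the conformal class by $g=v^*h$.

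Put
$$v_t=\Pi(v+tV),\qquad b_V=\frac{d}{dt}\Big|_{t=0}v_t^*h.$$
The tensor $b_V$ is linear in $V$ and is supported in $\operatorname{supp}V$. There, the singular values of $dv_t$ with respect to $g+tb_V$ are $1+O(t^2)$. The energy and area densities differ by $\frac12(s_1-s_2)^2$, so
$$E(v_t,g+tb_V)=A(v_t)+O(t^4).$$
Thus $E''(\xi)\le-c\|\xi\|^2$ on the $(k+1)$-dimensional space of variations $\xi=(V,b_V)$, for some $c>0$. (The role of the conformal structure in comparing the two second variations is studied in [EM].)

Transplant these variations by $\phi_n$, after rescaling $g_n$ conformally so that $\phi_n^*g_n\to g$ uniformly on their supports. The integrand of $E''$ is continuous in $(u,du,g)$ and has quadratic growth in $du$. By (B3), the second variations and the norms converge, uniformly on the unit sphere of this finite-dimensional space. This contradicts $\varepsilon_n$-goodness for large $n$. ∎

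## 4. Properties of the families

We first define the smooth structure in Type II. Let $\tau$ be a $(k+1)$-simplex, with adjacent top simplices $\sigma$ and $\sigma'$. The map $f|_\tau$ has rank $k$. Choose continuous functions $s,t$ on $\sigma\cup\sigma'$, affine on each simplex, such that:

* $(f,s)$ is an affine coordinate system on $\tau$;
* $t=0$ on $\tau$, $t>0$ inside $\sigma$, and $t<0$ inside $\sigma'$.

Then $(f,s,t)$ is a chart on the union of the three open simplices. These charts cover $P^\circ$. Distinct charts overlap only in open top simplices, where the transition maps are affine. So $P^\circ$ is an oriented smooth manifold and $f$ is a submersion. Patching the Euclidean metrics of these finitely many charts gives a smooth metric $\gamma$, uniformly equivalent to the piecewise flat one.

**Lemma 4.1.** *Let $u$ be a sweepout and $g$ a fibre metric, of either type.*

(a) *Each $(u_x,g_x)$ is a pair. The surfaces $\overline{\Sigma}_x$ have bounded genus and a bounded number of components.*

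(b) *$E(u_x,g_x)$ and $A(u_x)$ are continuous in $x$.*

(c) *For every $\theta>0$ there is a fibre metric $g'$ with $E(u_x,g'_x)\le A(u_x)+\theta$ for all $x$.*

(d) *If the slice at $x$ is $\varepsilon$-good, then all nearby slices are $2\varepsilon$-good.*

(e) *In Type II, every continuous map $P\to N$ is homotopic to a sweepout.*

*Proof.* Parts (a) and (b) are clear in Type I.

(a) The map $f$ is injective on each simplex of dimension at most $k$, so $f^{-1}(x)$ meets the $k$-skeleton in a finite set. If it meets the interior of a top simplex, it cuts that simplex in a convex polygon. The vertices of this polygon lie in the $k$-skeleton, and its open sides lie in open $(k+1)$-simplices. The charts show that the sides are matched in pairs.

Gluing these boundedly many polygons along their sides gives a closed oriented surface with a flat cone metric. The complement of its vertices is $\Sigma_x$. The metric $g_x$ is uniformly equivalent to the cone metric. So the ends of $(\Sigma_x,g_x)$ have infinite modulus and are punctures.

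(b) On a top simplex $\sigma$, use affine coordinates $(x,z)$ with $x=f$. The densities are bounded, and are continuous in the interior of $\sigma$. For every $x$, the set $f^{-1}(x)\cap\partial\sigma$ has dimension at most one. Dominated convergence in $z$ applies.

(c) In Type II, take $g'=u^*h+\delta\gamma$ on the fibres. Then, uniformly in $x$,
$$E(u_x,g'_x)\le\operatorname{Area}(\Sigma_x,g'_x)\le A(u_x)+C(u)\sqrt\delta.$$

In Type I, fix a smooth metric $\gamma$ and a point $x$. Consider the measurable metric equal to $u_x^*h+\delta\gamma$ on $\{|du_x|\le R\}$ and to $\gamma$ elsewhere. For $R$ large and then $\delta$ small, it gives energy less than $A(u_x)+\theta$. Approximate it almost everywhere by smooth metrics with uniform upper and lower bounds. This gives a smooth metric with the same strict inequality, which persists near $x$.

Conformal classes correspond to positive symmetric tensors $\alpha$ with $\det_\gamma\alpha=1$, and the energy $\frac12\int\langle\alpha,u_x^*h\rangle\,d{\rm vol}_\gamma$ is linear in $\alpha$. Patch the local choices of $\alpha$ by a partition of unity on $X$. By Minkowski's determinant inequality, the result has determinant at least $1$. Normalizing it therefore does not increase the energy.

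(d) In Type I this is Lemma 2.1. In Type II, suppose $x_j\to x$ and the slices at $x_j$ are not $2\varepsilon$-good. Choose a compactly supported logarithmic cutoff on $\Sigma_x$ satisfying (2), and extend it to $\chi\in C_c^\infty(P^\circ,[0,1])$. By (b), condition (2) also holds on $\Sigma_{x_j}$ for large $j$. By Lemma 2.2, variations supported in $\operatorname{supp}\chi$ show that these slices are not $\frac32\varepsilon$-good.

Since $f$ is a submersion, it is a product near any compact subset of $\Sigma_x$. So there are a relatively compact open set $O\subset\Sigma_x$ and embeddings $O\to\Sigma_{x_j}$, converging smoothly to the inclusion, whose images contain $\Sigma_{x_j}\cap\operatorname{supp}\chi$. The pullbacks of $(u,g)$ converge uniformly on $O$ together with their derivatives. Transferring the variations to $\Sigma_x$ and using (1) contradicts $\varepsilon$-goodness.

(e) Approximate the map uniformly by a piecewise affine map $w:P\to\mathbb R^q$. Take a locally finite partition of unity $(\psi_i)_{i\ge1}$ on $P^\circ$, with compact supports in charts. Mollification gives smooth maps $w_i$ such that, on $\operatorname{supp}\psi_i$,
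$$|dw_i|\le C,\qquad (1+|d\psi_i|)\,|w_i-w|\le2^{-i}\delta.$$
Then $\sum\psi_iw_i$ has bounded gradient, is $\delta$-close to $w$, and extends continuously by $w$ on the $k$-skeleton. Compose it with $\Pi$. ∎

## 5. Proof of Theorem A

The general position step in the next lemma follows the idea of the index estimates in [LS] and [MN].

**Lemma 5.1.** *Given $\Lambda,\varepsilon,r>0$, there is $c=c(\Lambda,\varepsilon,r,k,N)>0$ with the following property. Let $(u,g)$ be a sweepout with a fibre metric, whose energies $E_x$ are at most $\Lambda$. Let $K\subset X\setminus Y$ be a compact set over which no slice is $\varepsilon$-good. Then for every $\eta>0$ there is $(u',g')$, equal to $(u,g)$ over $Y$ and with $u'$ homotopic to $u$ relative to $Y$, such that*
$$\|(u'_x-u_x,\ g'_x-g_x)\|\le r\quad\text{and}\quad E(u'_x,g'_x)\le E_x+\eta\qquad(x\in X),$$
$$E(u'_x,g'_x)\le E_x-c\qquad(x\in K).$$

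*Proof.* A subscript $y$ refers to the slice $(u_y,g_y)$. A function on $X$ is called smooth if it is the restriction of a smooth function. Every variation of one slice extends to the family: constantly in Type I, and smoothly with compact support in $P^\circ$ in Type II. The norms and derivatives associated with such extensions are continuous in $y$.

Each $x\in K$ therefore has a neighbourhood $U\subset X\setminus Y$ on which one of the following holds.

* **(i)** There is $\zeta$ with $\|\zeta\|_y\le1$ and $E_y'(\zeta)\le-\varepsilon$ for $y\in U$.
* **(ii)** There is $\zeta=(\zeta_0,\dots,\zeta_k)$ with $\|z\cdot\zeta\|_y\le|z|$ and $E''_y(z\cdot\zeta)\le-\frac\varepsilon2|z|^2$ for $y\in U$ and $z\in\mathbb R^{k+1}$.

To obtain (ii), choose a basis of the negative space with $E_x''(z\cdot\zeta)=-\varepsilon|z|^2$. Then $\|z\cdot\zeta\|_x<|z|$ for $z\ne0$.

Triangulate $X$ finely, and consider the open stars of the vertices of the barycentric subdivision. Colour each star by the dimension of the simplex whose barycentre is its centre. There are at most $k+1$ colours, and stars of the same colour are disjoint. Keep the stars $O_i$ that meet $K$. If the triangulation is fine enough, each lies in one of the neighbourhoods $U$. Choose smooth $\varphi_i:X\to[0,1]$, compactly supported in $O_i$, such that the sets $\{\varphi_i=1\}$ cover $K$.

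Choose $r'\le\frac12$ with $C_0r'\le\varepsilon/4$. Take it so small that, whenever $\|(V,b)\|\le r'$, the map $\Pi(u+V)$ takes values in $N$ and $\|(\Pi(u+V)-u,b)\|\le r$. This can be done with $r'$ depending only on $\Lambda,\varepsilon,r,N$, because
$$d\big(\Pi(u+V)-u\big)=\big(d\Pi(u+V)-d\Pi(u)\big)du+d\Pi(u+V)\,dV.$$
Put $s=r'/(k+1)$ and $\eta'=\min(\eta,\varepsilon s^2/16)$.

Starting from $\xi=0$, we modify $\xi$ one colour at a time. Each colour adds at most $s$ to $\|\xi\|_y$, so $\|\xi\|_y\le r'$ throughout. Consider a star $O_i$ of the current colour.

In case (i), add $s\varphi_i(y)\zeta$ to $\xi$. By (1), the derivative of $\mathcal E_y$ in the direction $\zeta$ is at most $-\varepsilon/2$ along this segment. So $\mathcal E_y$ decreases by at least $\varepsilon s\varphi_i/2\ge\varepsilon s^2\varphi_i^2/8$.

In case (ii), consider the continuous map
$$G:X\to\mathbb R^{k+1},\qquad G_j(y)=D\mathcal E_y(\xi)(\zeta_j).$$
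There is a smooth, nowhere vanishing $\tilde G$ with $|G-\tilde G|\le\eta'$. Indeed, a smooth approximation of $G$ has image of measure zero because $\dim X\le k$, so a small translate of it avoids $0$.

Add $z(y)\cdot\zeta$ to $\xi$, where $z=-s\varphi_i\tilde G/|\tilde G|$. By (1), the second derivative along this segment is at most $-\frac\varepsilon4|z|^2$. So the change in $\mathcal E_y$ is at most
$$G\cdot z-\frac\varepsilon8|z|^2\le\eta's-\frac{\varepsilon s^2}8\varphi_i^2.$$

After all colours have been treated, $\xi=(V,b)$ vanishes over $Y$ and satisfies
$$\mathcal E_y(\xi)\le E_y+\eta'-\frac{\varepsilon s^2}8\sum_i\varphi_i(y)^2.$$
Take $u'=\Pi(u+V)$, $g'=g+b$ and $c=\varepsilon s^2/16$. The homotopy is $\Pi(u+tV)$. ∎

*Proof of Theorem A.* By Lemma 4.1(c), equip $u^n$ with a fibre metric for which $E\le A+1/n$ on every slice. Its maximal energy is $W+o(1)$. Put $\Lambda=W+1$ and $a'=(a+W)/2$, and consider only large $n$. Over $Y$ the energies are less than $a'$.

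For a sweepout with a fibre metric, let $K_j$ be the closure of
$$\{x:\ E_x\ge a'\text{ and the slice at }x\text{ is not }(2/j)\text{-good}\}.$$
By Lemma 4.1(d), no slice over $K_j$ is $(1/j)$-good. For the sweepouts used below, $K_j$ is disjoint from $Y$ by Lemma 4.1(b).

*Part 1.* Fix $j$. Apply Lemma 5.1 to $u^n$ and $K_j$, with $\varepsilon=1/j$, $r=1$ and $\eta=1/n$. The new sweepout belongs to $\mathcal A$, so it has a slice $x$ of energy at least $W$.

The constant $c$ does not depend on $n$, so $x\notin K_j$ for large $n$. The original slice at $x$ has energy at least $W-1/n>a'$, and is therefore $(2/j)$-good. Let $j\to\infty$ slowly with $n$, and apply Theorem 3.1.

*Part 2.* Choose $r_j>0$ with
$$\sum_jr_j\le\frac18,\qquad 2\sum_{i\ge j}r_i\le\kappa(2/j)\quad\text{for all }j.$$
Let $c_j$ be the constant of Lemma 5.1 for $\varepsilon=1/j$ and $r=r_j$. These constants do not depend on $n$.

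Starting from $u^n$, apply Lemma 5.1 successively for $j=1,\dots,n$. At step $j$, use the set $K_j$ of the current sweepout, with $\varepsilon=1/j$, $r=r_j$ and $\eta=n^{-2}$. Call the result $(\rho^n,g^n)$.

On any slice, the increases in energy sum to at most $1/n$. So all energies stay below $\Lambda$. Since $\rho^n\in\mathcal A$, we get $\max_xE(\rho^n_x,g^n_x)\to W$.

Suppose $E(\rho^n_{x_n},g^n_{x_n})\to W$ along a subsequence, and fix $j$. If $x_n$ belonged to $K_j$ at step $j$, its final energy would be at most $W+o(1)-c_j$. So $x_n\notin K_j$ for large $n$. Its energy just before step $j$ was at least its final energy minus $1/n$, which exceeds $a'$. Hence the slice was $(2/j)$-good at that time.

All intermediate metrics, and hence their norms on variations, are within a factor $2$ of each other. So step $j$ and all later steps together move the slice by at most $2\sum_{i\ge j}r_i\le\kappa(2/j)$. By Lemma 2.1, the final slice is $(4/j)$-good.

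Since $j$ was arbitrary, Theorem 3.1 gives a subsequence that bubble converges to an element of $\mathcal C$. The varifold assertion follows by contradiction. ∎

## 6. Applications

Positivity of the width follows from Almgren's filling argument [Al], which we include. We use two theorems of Federer–Fleming [FF]. First, integral currents compute $H_*(N;\mathbb Z)$. Second, every integral cycle in $N$ of positive dimension and sufficiently small mass $m$ bounds an integral current of mass at most $C(N)m$.

**Lemma 6.1.** *There is $\alpha=\alpha(N,k)>0$ with the following property. Let $u:P\to N$ be a Type II sweepout, or a Lipschitz sweepout on $P=[0,1]\times\Sigma$ whose end slices have zero area. If the cycle $u_\#[P]$ is nonzero in integral homology, then $\max_xA(u_x)\ge\alpha$.*

*Proof.* In the product case let $f$ be the projection to $[0,1]$. Divide $\mathbb R^k$, or $[0,1]$, into cubes of side $\ell$. For each oriented $j$-dimensional face $Q$, let $T_Q=u_\#[f^{-1}(Q)]$, an integral $(j+2)$-current.

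Orienting base directions first, we have $\partial T_Q=T_{\partial Q}$. In Type II, the identity $\partial[f^{-1}(Q)]=[f^{-1}(\partial Q)]$ holds on $P^\circ$ because $f$ is a submersion. The rest of $f^{-1}(Q)$ is a polyhedron of dimension at most $j$, which supports no nonzero $(j+1)$-chain.

Suppose all slices have area less than $\alpha$. Then $T_Q$ has mass less than $\alpha$ for $j=0$. For $j\ge1$ its mass is at most $C(u,f)\ell^j$, which is less than $\alpha$ if $\ell$ is small.

By induction on $j$, choose integral currents $R_Q$ of mass at most $C(N,k)\alpha$ with
$$\partial R_Q=T_Q-R_{\partial Q}.$$
The right side is a cycle by the previous step, so this is possible if $\alpha$ is small. Take $R_Q=0$ for faces missing $f(P)$, and at the two endpoints in the product case. When we sum over the top-dimensional cubes, the terms $R_{\partial Q}$ cancel. Hence $u_\#[P]=\partial\sum R_Q$, a contradiction. ∎

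*Proof of Theorem B.* A nonzero class in $H_d(N;\mathbb Z)$ is represented by a continuous map from a closed oriented $d$-pseudomanifold $P$. To obtain it, glue the simplices of a singular cycle along cancelling pairs of faces and subdivide twice [Ha, §2.1].

Put $k=d-2$, and define $f$ by sending the vertices of $P$ to points of $\mathbb R^k$ in general position. Let $Y=\emptyset$, and let $\mathcal A$ consist of the sweepouts homotopic to the given map. It is nonempty by Lemma 4.1(e), and $W>0$ by Lemma 6.1. Theorem A gives a minimal surface of area $W$ and index at most $d-2$. Any nonconstant component has the required properties.

For the second assertion, use the fundamental class of $N$, or of its orientable double cover. Projection from a Riemannian cover preserves minimality and index. ∎

Finally, we return to Zhou's question.

**Corollary C.** (a) *In Theorem A for tori, suppose $N$ has no nonconstant minimal sphere of area at most $W$ and index at most $k$. Then every element of $\mathcal C$ has exactly one nonconstant component, and it is a torus of area $W$.*

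(b) *Suppose $N$ has dimension $d\ge6$, positive isotropic curvature, and finite nontrivial fundamental group. Then $N$ contains a nonconstant branched minimal torus of index at most one.*

*Proof.* (a) Every spherical component is constant, the total genus is at most one, and the total area is $W>0$.

(b) Micallef and Moore [MM] proved that $\pi_2(N)=0$, and that every nonconstant harmonic sphere has energy index at least $\lfloor(d-2)/2\rfloor\ge2$. The same holds in finite covers.

The area index is at least the energy index. Indeed, cut off a negative space for energy near the branch points. Since $A\le E$, with equality at the given map, this space is also negative for area. The second variation of area depends only on normal components, so normal projection is injective on the space.

Pass to a finite cover $N'$ with fundamental group $\mathbb Z/p$, where $p$ is prime. The lens space $L=L(p,1)$ has one cell in each dimension from $0$ to $3$. Since $\pi_2(N')=0$, there is a smooth map $L\to N'$ inducing an isomorphism on $\pi_1$.

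The space $L$ is the $3$-skeleton of $K(\mathbb Z/p,1)$. So the composite $L\to N'\to K(\mathbb Z/p,1)$ sends $[L]$ to a generator of $H_3(\mathbb Z/p;\mathbb Z)=\mathbb Z/p$. In particular, $[L]$ has nonzero image in $H_3(N';\mathbb Z)$.

The genus one Heegaard splitting of $L$ now gives a smooth sweepout $\beta:[0,1]\times T^2\to N'$. It represents this class, and its end slices have zero area. Let $\mathcal A$ be its homotopy class relative to the endpoints.

For $u\in\mathcal A$, approximate $u-\beta$ uniformly in $C^0\cap W^{1,2}$ by a piecewise linear path of smooth maps vanishing at the endpoints. Adding $\beta$ and projecting to $N'$ gives Lipschitz sweepouts in $\mathcal A$ whose areas approximate those of $u$ uniformly. Hence $W>0$ by Lemma 6.1. Apply part (a) with $k=1$, and project the torus to $N$. ∎

Chow and Wang [CW] improved the lower bound for the energy index of spheres to $d-3$. With their bound, the same proof gives (b) for $d=5$.
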